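\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remarks}[theorem]{Remarks}
\setlist[enumerate]{label=\textup{(\roman*)},itemsep=2pt,topsep=3pt}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathcal Q}
\newcommand{\N}{\mathcal N}
\newcommand{\LL}{\mathcal L}
\newcommand{\U}{\mathcal U}
\newcommand{\RR}{\mathcal R}
\newcommand{\DX}{\Delta_{\mathrm X}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\title{Complete localization on planar bond-percolation graphs\\ with weak site disorder}
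\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Neumann, Pseudo-Dirichlet and Dirichlet Laplacians on
bond-percolation graphs in $\Z^2$, perturbed by independent site potentials
with a bounded, lower semicontinuous density of compact support. For every
bond probability $p<1$, and however weak the potential, the spectrum is almost
surely pure point with exponentially decaying eigenfunctions. Exponential
dynamical localization holds away from finitely many energies; for a uniform
distribution these are the two spectral edges. In particular, the infinite
cluster carries no extended states at any $p<1$. The proof uses dangling ends
of clusters as scatterers with exactly uniform phases. Its main step is a
localization theorem for arbitrary planar scattering networks with
time-reversal symmetry.
\end{abstract}

\section*{Introduction}

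A random walk on the infinite cluster of supercritical bond percolation
diffuses. Whether a quantum particle can also travel through the cluster is the
problem of quantum percolation. In spectral terms, it asks whether the
Laplacian of the percolation graph has continuous spectrum. Kirsch and M\"uller
\cite{KiMu06} determined the Lifshits tails of three such Laplacians below the
percolation threshold $p_c$. They also recorded the expectation that continuous
spectrum appears above a second threshold $p_q>p_c$. We show that in two
dimensions there is no such threshold below $p=1$, once the Laplacian is
perturbed by an arbitrarily weak random potential with a density. The whole
spectrum is then pure point, and the eigenfunctions decay exponentially. We do
not settle the case without a potential, which remains open, and we do not
treat $p=1$.

In physics, the scaling theory of localization \cite{AbAn79} predicts that all
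states of a two-dimensional disordered system with time-reversal symmetry and
no spin-orbit coupling are localized. For percolation this has been disputed
since the early work \cite{KiEg72,ShAh82}. Transfer-matrix computations
\cite{SoGr91} support localization for all $p<1$, whereas series expansions
\cite{DaCh00} were read as evidence of a transition. Our theorem shows that a
metallic phase, if it existed, would not survive any amount of continuous site
disorder of the kind considered here.

Rigorous work on percolation Hamiltonians on $\Z^d$ has mostly concerned the
integrated density of states \cite{Ves05,KiMu06,MuSt07}. On regular trees,
absolutely continuous spectrum is present for $p$ near one \cite{Bor15} and
absent for $p$ near $p_c$ \cite{BeOl26}. With a random potential, the
fractional-moment method \cite{AiMo93} gives localization on any graph of
bounded degree, but only at strong disorder or extreme energies. The closest
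result to ours is the recent preprint \cite{Ope26}. It proves pure-point
spectrum for the Anderson model on the full lattice $\Z^2$ with uniformly
distributed potentials of any strength, and asserts neither exponential decay
of eigenfunctions nor dynamical localization. We know of no earlier proof of
these two properties in the bulk of the spectrum of a planar lattice model
with weak bounded disorder.

We owe the general route to \cite{Ope26}. Rare local configurations are treated
as absorbing ports, and a port is closed by inserting a Cauchy variable. A
Dirichlet energy of the scattering matrix decreases on average under closing.
One shows that the open system is screened, that the energy tends to zero, and
that this forces decay of the Green function. The energy identity in
Lemma~\ref{oneport}(iii) and the use of Lemma~\ref{several}(iii) are taken from
there, as is the idea of deriving screening from genericity of the potential.
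Two ingredients are specific to this paper. First, dangling ends provide ports
whose law is exactly Cauchy, so that no hierarchy of approximate ports is
needed. Second, we prove the vanishing of the energy by a different argument,
which applies to deterministic networks. We close ports in the order of their
jump lengths, which bounds their total coupling. We then condition on
resonances to detect the interference between time-reversed paths.

Section~\ref{defres} contains the definitions and the main result,
Theorem~\ref{main}. The proofs are in Section~\ref{proofs}. They do not depend
on any result of \cite{Ope26}.

\section{Definitions and Results}\label{defres}

\subsection{Bond-percolation graphs}

A \emph{bond} is an unordered pair of nearest neighbours in $\Z^2$. We write
$|\cdot|$ for the Euclidean norm, $|\cdot|_\infty$ for the maximum norm, and
$\Box_t:=[-t,t[^2$. Distances from sets are measured in the maximum norm.

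\begin{definition}
Fix $p\in\,]0,1[$. Let $\omega_{xy}\in\{0,1\}$ be independent variables indexed
by the bonds, with $\PP(\omega_{xy}=1)=p$. A bond is \emph{open} if
$\omega_{xy}=1$. The \emph{bond-percolation graph} has vertex set $\Z^2$ and
the open bonds as edges. Its connected components are the \emph{clusters}, and
$d(x)$ is the degree of $x$.
\end{definition}

Almost surely there is an infinite cluster if and only if $p>1/2$, and it is
then unique \cite{Gri99}.

\subsection{Percolation Hamiltonians}

\begin{definition}
For $\mathrm X\in\{\mathrm N,\widetilde{\mathrm D},\mathrm D\}$, the
\emph{Neumann}, \emph{Pseudo-Dirichlet} and \emph{Dirichlet Laplacians} act on
$\ell^2(\Z^2)$ by
\begin{equation}
(\DX u)(x):=d_{\mathrm X}(x)u(x)-\sum_{y:\,|y-x|=1}\omega_{xy}u(y),
\end{equation}
where $d_{\mathrm N}:=d$, $d_{\widetilde{\mathrm D}}:=4$ and
$d_{\mathrm D}:=8-d$. Let $\varrho$ be a bounded, lower semicontinuous
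probability density with compact support. Let $(V_x)_{x\in\Z^2}$ be independent
with density $\varrho$, and independent of the bonds. We put
\begin{equation}
H:=\DX+V,\qquad \U:=\{v:\varrho(v)>0\}+\,]0,8[\,.
\end{equation}
For finite $\Lambda\subset\Z^2$, let $H_\Lambda$ be the submatrix of $H$
indexed by $\Lambda$, and let $G_\Lambda(x,y;E)$ be the entries of
$(H_\Lambda-E)^{-1}$.
\end{definition}

\begin{remarks}
\begin{enumerate}
\item These are the Laplacians of \cite{KiMu06}. They obey $0\le\DX\le8$.
\item The uniform distribution on $]{-\lambda},\lambda[$ is allowed for every
$\lambda>0$. It gives $\U=\,]{-\lambda},8+\lambda[$.
\item A fixed $E\in\R$ is almost surely not an eigenvalue of any $H_\Lambda$,
because $\det(H_\Lambda-E)$ is a non-zero polynomial in the potentials.
\end{enumerate}
\end{remarks}

\subsection{Results}

The basic spectral facts are the following.

\begin{lemma}\label{basic}
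The set $\overline\U\setminus\U$ is finite. Almost surely
$\spec H=\overline\U$, and $H$ has no eigenvalue in $\overline\U\setminus\U$.
\end{lemma}

Our main result is

\begin{theorem}\label{main}
Let $p\in\,]0,1[$ and $\mathrm X\in\{\mathrm N,\widetilde{\mathrm D},\mathrm D\}$.
\begin{enumerate}
\item Almost surely $\ell^2(\Z^2)$ has an orthonormal basis of exponentially
decaying eigenfunctions of $H$.
\item For every compact $I\subset\U$ there are $C,\mu>0$ such that, for all
$x,y\in\Z^2$,
\begin{equation}\label{dyn}
\E\,\sup_{|\phi|\le1}\bigl|\langle\delta_x,\phi(H)1_I(H)\delta_y\rangle\bigr|
\le Ce^{-\mu|x-y|}.
\end{equation}
The supremum is over Borel functions, and so includes $\phi(H)=e^{-itH}$ for
all $t\in\R$.
\end{enumerate}
\end{theorem}

\begin{remarks}
\begin{enumerate}
\item The operator $H$ is a direct sum over clusters. The theorem therefore
holds for its restriction to the infinite cluster.
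\item We need $p<1$ to have dangling ends. We need the potential to make their
scattering phases exactly uniform. For $V=0$ these phases take only countably
many values, and the proof does not apply. We obtain no useful bound on $\mu$
as $p\uparrow1$ or as the potential shrinks to zero.
\item The dimension enters through Proposition~\ref{network}. A planar square
of side $L$ has energy of order $L^2$, so its ports with jump length of order
$L$ have a total coupling that is bounded uniformly in $L$.
\end{enumerate}
\end{remarks}

\section{Proofs}\label{proofs}

\begin{proof}[Proof of Lemma~\ref{basic}]
The set $\U$ is open and bounded, and each of its components has length at
least $8$. So it has finitely many components. Since $\|\DX-4\|\le4$, we have
$\spec H\subseteq\overline\U$. If $\varrho(v)>0$, there are almost surely
arbitrarily large squares in which all bonds are open and $V$ is arbitrarily
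close to $v$. Weyl sequences of the lattice Laplacian placed in these squares
give $v+[0,8]\subseteq\spec H$. A countable dense set of such $v$ yields
equality. The last claim follows from the spectral averaging bound
$\E\langle\delta_x,1_B(H)\delta_x\rangle\le\|\varrho\|_\infty|B|$ for Borel
sets $B$, see \cite{AiWa15}.
\end{proof}

We next collect the properties of scattering networks. Then we state the key
estimates and deduce Theorem~\ref{main}. The key estimates are proved
afterwards.

\subsection{Scattering networks}

\begin{definition}
A \emph{network} is a finite set $P$ of \emph{ports} together with a unitary
matrix $S=S^{\top}$ on $\C^P$. Let $D\subseteq P$, $R:=P\setminus D$ and
$Z:=\operatorname{diag}(z_k)_{k\in D}$ with $|z_k|=1$. \emph{Closing} $D$ gives
the network
\begin{equation}\label{close}
S^D:=S_{RR}+S_{RD}Z(1-S_{DD}Z)^{-1}S_{DR}
\end{equation}
on the \emph{open} ports $R$. Unless stated otherwise, the phases $z_k$ are
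independent and uniform on the unit circle.
\end{definition}

Formula \eqref{close} maps incoming to outgoing amplitudes on $R$ when the
outgoing amplitude at each $k\in D$ is fed back with the factor $z_k$. Hence,
for almost all phases, $S^D$ is defined, symmetric and unitary, and can be
computed one port at a time in any order. The order may depend on the phases
already used.

For \emph{data} $f:P\to\R^q$ we define, with the convention $0/0=0$,
\begin{equation}
\begin{gathered}
K_{xy}:=|S_{xy}|^2,\qquad T_x:=\sum_{y\ne x}K_{xy},\qquad
w_x:=\sum_yK_{xy}(f_x-f_y),\\
e_x:=\sum_yK_{xy}|f_x-f_y|^2,\qquad \theta_x^2:=e_x/T_x,\qquad
\Q:=\tfrac12\sum_xe_x .
\end{gathered}
\end{equation}
We call $T_x$ the \emph{coupling} of $x$, $\theta_x$ its \emph{jump length},
and $\Q$ the \emph{energy}. For real scalar data let
$F:=\operatorname{diag}(f)$ and
\begin{equation}\label{Wdef}
W:=F-SFS^*=[F,S]S^*.
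\end{equation}
Then $W=W^*$, $W_{xx}=w_x$, $\sum_y|W_{xy}|^2=e_x$ and $\Q=\tr FW$.

Consider closing a single port $j$, and denote new values by a prime. Put
$b:=S_{jj}$ and $u:=(S_{xj})_{x\neq j}$. If $T_j=0$, the other entries do not
change. Otherwise, on the remaining ports,
\begin{equation}\label{gamma}
S'=S+\gamma uu^\top,\qquad
\gamma=\frac{z_j}{1-bz_j}=\frac{\bar b+\zeta}{T_j},\qquad
\zeta:=\frac{z_j-\bar b}{1-bz_j}.
\end{equation}
Here $|\zeta|=1$, $|\gamma|\le2/T_j$, $\E\gamma=\E\gamma^2=0$ and
$\E|\gamma|^2=1/T_j$.

\begin{lemma}\label{oneport}
Close a port $j$ with $T_j>0$.
\begin{enumerate}
\item $T_x'\le T_x-2\re(\gamma\overline{S_{xx}}S_{xj}^2)$ for $x\ne j$. In
particular $\E T'_x\le T_x$.
\item For $\psi:P\to[0,\infty[$, the sum $B_\psi:=\sum_x\psi_xe_x$ over the
open ports obeys
\begin{equation}\label{weight}
\E B'_\psi-B_\psi\le-2\psi_j\frac{|w_j|^2}{T_j}
+3e_j\Bigl(\sum_x\frac{K_{jx}}{T_j}(\psi_x-\psi_j)^2\Bigr)^{1/2}.
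\end{equation}
\item $\Q'=\Q+2\re(\gamma X_j)-|\gamma|^2|w_j|^2$, where $X_j$ does not depend
on $z_j$ and $|X_j|\le e_j$. For scalar data and $v:=(W_{xj})_{x\ne j}$,
\begin{equation}\label{Wnew}
W'=W+\gamma uv^*+\bar\gamma vu^*+|\gamma|^2w_j\,uu^*.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from $T'_x=1-|S_{xx}+\gamma S_{xj}^2|^2$. For the rest we may
subtract a constant and assume $f_j=0$.

By \eqref{gamma}, $\E K'_{xy}=K_{xy}+K_{xj}K_{jy}/T_j$. Let $\nu$ be the
probability measure $K_{jx}/T_j$ on $P\setminus\{j\}$, and put
$m:=\int f\,d\nu=-w_j/T_j$. Then
$\E e'_x=e_x+K_{xj}(\theta_j^2-2f_x\cdot m)$. Therefore
\[
\E B'_\psi-B_\psi=-2\psi_jT_j|m|^2
+T_j\int(\psi-\psi_j)(\theta_j^2-2f\cdot m)\,d\nu .
\]
The last bracket has norm at most $3\theta_j^2$ in $L^2(\nu)$, which gives
(ii).

For (iii) take scalar data, and let $A$ be $S$ without the row and column $j$.
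On the remaining ports $W=F-AFA^*$, $v=-AF\bar u$ and $w_j=-u^*Fu$. Expanding
$F-S'FS'^*$ gives \eqref{Wnew}. Taking the trace against $F$ gives the formula
for $\Q'$, with $X_j=v^*Fu$ and $|X_j|\le\|Fu\|^2=e_j$. For vector data, sum
over the components.
\end{proof}

In particular the energy is a supermartingale. The \emph{loss} of a set
$I\subseteq P$ is
\begin{equation}\label{loss}
\LL:=\Q-\E\Q^I=\E\sum_{j\in I}|w_j|^2/T_j\ \ge0,
\end{equation}
where $\Q^I$ is the energy of $S^I$. The ports are closed in any order, and
each term is evaluated just before its port is closed. The same convention
applies to all sums over closed ports below.

\begin{lemma}\label{several}
\begin{enumerate}
\item If $v\in\C^R$, then $\E\|S^Dv-S_{RR}v\|^2=\|S_{DR}v\|^2$.
\item Let $\N$ be the sum of $T_k$ over the open ports of a set $I$, and let
$\N_0$ be its initial value. Close ports of $I$ by any adapted rule. Then
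$\E\N+\E\sum_{j\text{ closed}}T_j\le\N_0$ and
$\|\N\|_{L^2}\le\N_0+\sqrt{2\N_0}$. A single closing increases $\N$ by at most
$4$, whatever the phase.
\item There is an absolute constant $c_0$ such that, for $x\in R$ and
$O\subseteq R$,
\[
\E\|S^D_{Ox}-S_{Ox}\|^{1/2}\le c_0\|S_{OD}\|_{\HS}^{1/2}\|S_{Dx}\|^{1/2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\E\gamma=0$, we have $\E S^D=S_{RR}$. Unitarity of $S^D$ and $S$ now
gives (i). Lemma~\ref{oneport}(i) gives $\N'\le\N-T_j+2\re(\gamma c)$ with
$|c|\le T_j$. The last term has mean zero, variance at most $2T_j$ and modulus
at most $4$. This proves (ii).

Part (iii) is a form of Kolmogorov's inequality; compare
\cite[Lemma~3.1]{AiEl06}. For a contraction $U$, the function
$h(t):=\langle v,(1-tU)^{-1}v\rangle$ has non-negative real part in the unit
disc. Hence $|h|^{1/2}\le\sqrt2\re h^{1/2}$, and the mean of $|h|^{1/2}$ on the
circle is at most $\sqrt2\|v\|$. By polarization and scaling, the mean of
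$|\langle v',(1-tU)^{-1}v\rangle|^{1/2}$ is at most $c(\|v'\|\|v\|)^{1/2}$. The
law of $Z$ is that of $tZ$ for every $|t|=1$. Apply the bound with $U=S_{DD}Z$,
$v=S_{Dx}$ and $v'=(S_{OD}Z)^*\xi$, and average over a standard complex
Gaussian vector $\xi\in\C^O$.
\end{proof}

\begin{lemma}[Ordered closing]\label{ordered}
Let $D\subseteq P$ and $s>0$. Repeatedly close an open port of $D$ with the
smallest jump length, and stop when no port of $D$ with $\theta_k\le s$ is
left. Suppose that the sum of $e_k$ over the open ports of $D$ has expectation
at most $m$ at every stopping time. Then
\begin{equation}\label{moments}
\E\sum_{j\text{ closed}}T_j\theta_j^3\le3sm,\qquad
\E\sum_{j\text{ closed}}T_j\theta_j^4\le2s^2m .
\end{equation}
If the range of $f$ has diameter at most $s$, then for every $D\subseteq P$
\begin{equation}\label{L2}
\|\Q^D\|_{L^2}\le3(\Q+s^2).
\end{equation}
\end{lemma}

\begin{proof}
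Let $0<t<s$. At the first time when all open ports of $D$ have $\theta_k>t$,
their total coupling is at most $t^{-2}\sum e_k$. No port with $\theta_j>t$ has
been closed before. So Lemma~\ref{several}(ii) gives
$\E\sum_jT_j1_{\theta_j>t}\le m/t^2$. Integration against $3t^2\,dt$ and
$4t^3\,dt$ proves \eqref{moments}.

If the range of $f$ has diameter at most $s$, the procedure closes all of $D$,
and we may take $m=2\Q$. By Lemma~\ref{oneport}(iii),
$0\le\Q^D\le\Q+\sum_j2\re(\gamma X_j)$. This martingale has second moment at
most $2\,\E\sum_jT_j\theta_j^4\le8s^2\Q$.
\end{proof}

\subsection{The key estimates and the proof of Theorem \ref{main}}

Fix $E\in\U$ and an integer $a\ge4$. Tile $\Z^2$ by \emph{blocks}, the
translates of $\{0,\dots,a-1\}^2$ by $a\Z^2$. A \emph{region} is a finite union
of blocks. In the coordinates of a block, its \emph{core} is
$\{1,\dots,a-2\}^2$ and its \emph{ring} is the rest.

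A block is \emph{prepared} if all bonds within the core and within the ring are
open, and the only open bond between them joins $o:=(1,1)$ to $(0,1)$. The core
is then a dangling end, and we call $(0,1)$ the port of the block. Eliminating
the core by a Schur complement adds the real number $\sigma$ to the diagonal
entry at the port, where
\begin{equation}\label{sigma}
\sigma:=-G_{\mathrm{core}}(o,o;E).\qquad\text{We put}\quad
z:=\frac{\sigma+i}{\sigma-i}.
\end{equation}

\begin{lemma}[Uniform phases]\label{phases}
One can choose $a$ and mark some of the prepared blocks, independently in
different blocks, so that the following holds. Each block is marked with the
same probability $\delta>0$. Given the \emph{background}, that is, the bonds,
the marks and the potentials outside the marked cores, the phases $z$ of the
marked blocks are independent and uniform.
\end{lemma}

Fix this $a$. For a region $\Lambda$, let $H^0$ be the submatrix of $H_\Lambda$
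obtained by deleting the marked cores, and let $P$ be the set of ports of the
marked blocks in $\Lambda$. For an even multiple $r$ of $a$, tile $\Z^2$ by
$r\times r$ squares made of blocks, called \emph{cells}. We write $3Q$ and $5Q$
for the concentric enlargements of a square $Q$. A cell $Q$ is
\emph{$\kappa$-good} if every vector $u$ with $(H^0-E-i1_P)u=0$ on $5Q$
satisfies
\begin{equation}\label{good}
\sum_{x\in3Q}|u(x)|^2\le\kappa\sum_{x\in P\cap5Q}|u(x)|^2 .
\end{equation}
This event depends only on the blocks in $5Q$ and the bonds that touch them.

\begin{lemma}[Screening]\label{screen}
For every $\varepsilon>0$ there are $r$ and $\kappa$ such that, for every
region, each cell is $\kappa$-good with probability at least $1-\varepsilon$.
\end{lemma}

The next statement is the heart of the proof. Its only randomness is that of
the phases. For ports in the plane we use the data $f_x=x$, unless other data
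are indicated, and write $e(U)$ for the sum of $e_k$ over the open ports in
$U\subseteq\R^2$.

\begin{proposition}[Localization in planar networks]\label{network}
For all $g\ge1$ and $\varepsilon>0$ there are an integer $M\ge10$ and
$\varsigma>0$ with the following property. Consider a network with
$P\subset\R^2$, and let $n\ge1$ bound both the cardinality and the diameter of
$P$. Put $\RR:=\Box_{4M}\setminus\Box_M$ and assume the following.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\sum_Ue(U)^2\le g^2M^2$, where $U$ runs over the half-open unit squares
of the integer grid in $\RR$.
\item Let $\Gamma\subset\overline\RR$ be the boundary of an axis-parallel
square, and let $D\subseteq P$ have distance at least $1$ from $\Gamma$. Then
almost surely $|S^D_{xy}|\le\varsigma n^{-5}$ for all open ports $x,y$ on
opposite sides of $\Gamma$ and at distance at least $1$ from it.
\end{enumerate}
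Then closing $C:=P\cap(\Box_{3M}\setminus\Box_{2M})$ gives
\begin{equation}\label{smallcond}
\E\sum_{x\in\Box_{2M},\ y\notin\Box_{3M}}|S^C_{xy}|^2\le\varepsilon .
\end{equation}
\end{proposition}

These three statements will yield

\begin{proposition}[Polynomial decay]\label{poly}
For all sufficiently large $L$, all $x\in\Z^2$, all regions
$\Lambda\subset x+[-2L,2L]^2$ containing $x$, and all $y\in\Lambda$ with
$|x-y|_\infty\ge L$,
\begin{equation}\label{polyeq}
\E|G_\Lambda(x,y;E)|^{1/8}\le L^{-3}.
\end{equation}
\end{proposition}

We also use two standard facts \cite{AiMo93,Aiz94}; see \cite[Sects.~4
and~6]{Sto11} for an exposition. They rest on averaging over one or two
potentials, and hold for $A+V$ with any fixed finite real symmetric matrix $A$.
We apply them conditionally on the bonds. For $0<s<1$ there is $C$, depending
only on $s$ and $\varrho$, such that
\begin{gather}
\E\bigl[\,|G_\Lambda(x,y;E)|^s\bigm|\omega,\,(V_u)_{u\ne x,y}\bigr]\le C,
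\label{apriori}\\
\E\sum_{\lambda\in J}
\bigl|\langle\delta_x,1_{\{\lambda\}}(H_\Lambda)\delta_y\rangle\bigr|
\le C\Bigl(\int_J\E|G_\Lambda(x,y;E)|^s\,dE\Bigr)^{1/(2-s)} \label{correl}
\end{gather}
for all finite $\Lambda$, all real $E$ and all bounded open intervals $J$.

\begin{proof}[Proof of Theorem~\ref{main}]
Fix $E\in\U$ and a large $L$. The left side of \eqref{polyeq} is continuous in
the energy, since \eqref{apriori} gives uniform integrability. Up to
translations by $a\Z^2$ there are only finitely many choices of $\Lambda,x,y$.
So \eqref{polyeq} holds with $2L^{-3}$ at all energies in an open interval
$J\ni E$.

At such an energy, let $\tau(n)$ be the supremum of $\E|G_\Lambda(x,y)|^{1/8}$
over all regions $\Lambda$ and all $x,y\in\Lambda$ with $|x-y|_\infty\ge n$.
Let $B$ be the union of the blocks that meet $x+[-L,L]^2$, and let $B'$ be $B$
with one more layer of blocks. For $n>4L$, two applications of the resolvent
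identity give
\[
|G_\Lambda(x,y)|\le\sum_{u,u',v,v'}|G_{\Lambda\cap B}(x,u)|\,
|G_\Lambda(u',v)|\,|G_{\Lambda\setminus B'}(v',y)|.
\]
Here $(u,u')$ runs over the bonds in $\Lambda$ leaving $B$, and $(v,v')$ over
those leaving $B'$. The outer factors are independent of each other and of
$V_{u'},V_v$. Hence \eqref{apriori} gives
$\tau(n)\le C'L^2\cdot L^{-3}\,\tau(n-4L)$, with $C'$ independent of $L$. For
large $L$, therefore, $\tau$ decays exponentially, uniformly in $J$.

Insert this in \eqref{correl} and let $\Lambda\uparrow\Z^2$. The spectral
measures converge weakly, and total variation on an open interval is lower
semicontinuous. Fatou's lemma gives \eqref{dyn} with $J$ in place of $I$. A
finite cover of $I$ by such intervals proves (ii).

By the RAGE theorem, (ii) implies that the spectrum in $\U$ is almost surely
pure point. Moreover, (ii) shows that almost surely $1_{\{\lambda\}}(H)\delta_x$
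decays exponentially for all $\lambda\in\U$ and all $x$. These vectors span the
eigenspaces. Gram--Schmidt orthonormalization and Lemma~\ref{basic} give (i).
\end{proof}

\subsection{Dangling ends and screening}

\begin{proof}[Proof of Lemma~\ref{phases}]
Write $E=v+\mu$ with $\varrho(v)>0$ and $0<\mu<8$. Choose $\epsilon>0$ such
that $\varrho$ is bounded away from zero on $[v-2\epsilon,v+2\epsilon]$. Let
$A$ be the Laplacian $\DX$ of the core, regarded as an isolated cluster with
all its bonds open. Then $A=A_1\otimes1+1\otimes A_1$, where $A_1$ is a Jacobi
matrix whose eigenvalues become dense in $[0,4]$ as $a\to\infty$. The first
basis vector is cyclic for $A_1$. So the spectral measure of $A$ at the corner
$o$ charges every sum of two eigenvalues of $A_1$. For large $a$ it charges
both $]\mu-\epsilon,\mu[$ and $]\mu,\mu+\epsilon[$. By weak continuity, so does
the spectral measure of $A+V'$ for every diagonal $V'$ with
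$\|V'\|\le\epsilon'$, for some $\epsilon'\in\,]0,\epsilon]$.

Write the potential on the core as $v+t+V'$ with $\tr V'=0$. The joint density
of $(t,V')$ is bounded below on $\{|t|\le\epsilon,\ \|V'\|\le\epsilon'\}$. For
fixed $V'$ in this set, the rational function
\[
m(t):=\langle\delta_o,(A+V'+t-\mu)^{-1}\delta_o\rangle
\]
has at least two poles in $]{-\epsilon},\epsilon[$. Between consecutive poles
it takes every real value. The bond to the ring changes the diagonal entry at
$o$ by a constant $c\in\{1,0,-1\}$, so $\sigma=-m/(1+cm)$. Thus $t\mapsto z$ is
a rational, hence Lipschitz, map of $[-\epsilon,\epsilon]$ onto the unit
circle. The image of Lebesgue measure under this map dominates a positive
multiple of the uniform law $\nu_0$.

Integrating over $V'$, we see that the law $\nu$ of $z$ in a prepared block
dominates $\delta'\nu_0$ for some $\delta'>0$. Using independent extra
randomness, mark a prepared block with probability $\delta'(d\nu_0/d\nu)(z)$. A
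block is prepared with positive probability because $0<p<1$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{screen}]
We show that the following holds with probability tending to one as
$r\to\infty$, uniformly in the region: every real $u$ with $(H^0-E)u=0$ on $5Q$
and $u=0$ on $P\cap5Q$ vanishes on $3Q$. This suffices. Indeed, it implies the
same for complex solutions of $(H^0-E-i1_P)u=0$, and then \eqref{good} holds
with some finite random $\kappa$ by finite dimensionality. Only finitely many
shapes of the region near $Q$ occur, so a deterministic $\kappa$ can be chosen
at a small cost in probability.

Translate so that $Q=\Box_{r/2}$. Given $u$, let $U$ be its support. Let $Y$ be
the set of vertices at which $u$ vanishes and which are joined to $U$ by an
open bond. Put $n(t):=|U\cap\Box_t|$ for integers $t\le2r$.

\emph{Step 1. Almost surely, for all such $u$ and $t<2r$,}
\begin{equation}\label{count}
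|Y\cap\Box_t|\le25\,\bigl(n(t+1)-n(t)\bigr).
\end{equation}
Condition on the bonds and the marks. The remaining potentials have an
absolutely continuous joint law. Fix a candidate $U'$ for $U\cap\Box_{t+1}$.
Fix also a set $Y'\subset\Box_t\setminus U'$ of vertices at mutual distance
greater than $2$, each joined to $U'$ by an open bond. The equations at $Y'$ do
not involve the potential, and they are linearly independent conditions on
$u|_{U'}$. So $u|_{U'}$ ranges over an open subset of a space of dimension
$|U'|-|Y'|$. The equations at $U'\cap\Box_t$ express the potentials there as
smooth functions of $u|_{U'}$. If $|Y'|>|U'\setminus\Box_t|$, these potentials
therefore lie in a Lebesgue null set. There are finitely many pairs $U',Y'$,
and $Y\cap\Box_t$ contains a set $Y'$ as above with $25|Y'|\ge|Y\cap\Box_t|$.
This proves \eqref{count}.

\emph{Step 2. The set $Y$ is dense in $U$.} For $x\in\Box_{2r}$, let $N(x)$
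consist of the block of $x$ and the $\lceil r^{1/4}\rceil$ surrounding layers
of blocks. Explore the cluster of $x$ in $\Lambda\cap N(x)$, revealing each
block completely when it is first entered. A newly entered block is marked with
conditional probability $\delta$. It is entered through its ring, so the
cluster then contains its port. Consequently, except with probability
$O(r^2(1-\delta)^{r^{1/4}})$, each of these clusters either contains a port or
does not reach the outermost layer of $N(x)$.

Let $x\in U$. If its cluster contained no port, it would be an entire connected
component of $\Lambda$ with eigenvalue $E$, which has probability zero. So an
open path in $N(x)$ leads from $x$ to a port, where $u=0$. Hence $x$ is within
distance $\beta:=\lceil2ar^{1/4}\rceil$ of $Y$.

\emph{Step 3.} Steps 1 and 2 give
$n(t-\beta)\le c\beta^2(n(t+1)-n(t))$, with an absolute constant $c$. Hence
$n(t+1)\ge(1+c^{-1}\beta^{-2})\,n(t-\beta)$. If $n(3r/2)\ge1$, iteration gives
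$n(2r)\ge\exp(c'r/\beta^3)$ with $c'>0$. For large $r$ this contradicts
$n(2r)\le16r^2$.
\end{proof}

\subsection{Weak localization}

The next lemma says that ports of bounded total coupling cannot be closed
without loss, unless they carry almost no energy among themselves.

\begin{lemma}\label{core}
For all $N<\infty$ and $\varepsilon>0$ there is $\eta>0$ with the following
property. Consider any network, data $f:P\to[0,1]$, and a set $I\subseteq P$
with total coupling $\N\le N$ and loss $\LL\le\eta$. Then
\begin{equation}\label{coreeq}
\sum_{x,y\in I}|W_{xy}|^2\le\varepsilon
+\sum_{x\in I,\ k\notin I}K_{xk}(f_x-f_k)^2 .
\end{equation}
\end{lemma}

\begin{proof}
Define, with sums over distinct open ports of $I$,
\[
\Phi_1:=\sum_k|W_{kk}|,\qquad\Phi_2:=\sum_{k,y}|S_{yk}W_{yk}|,\qquad
\Phi_3:=\sum_{k,y,j}|S_{yk}S_{kj}W_{yj}| .
\]
Since $|w_k|\le T_k$ and $e_k\le T_k$, we have $\Phi_1,\Phi_2\le\N$. By
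\eqref{Wdef},
\[
\sum_{y,j\in I}|W_{yj}|^2=\sum_{y,j\in I}\overline{W_{yj}}
\sum_{k\neq y}(f_y-f_k)S_{yk}\overline{S_{jk}} .
\]
The terms with $k\in I$ contribute at most $\Phi_1+\Phi_2+\Phi_3$, according as
$j=y$, $j=k$, or all three indices differ. Let $\beta$ be the last sum in
\eqref{coreeq}. As $S$ is unitary, the terms with $k\notin I$ contribute at
most $\|W_{II}\|_{\HS}\sqrt\beta$. Hence
$\|W_{II}\|_{\HS}^2\le2(\Phi_1+\Phi_2+\Phi_3)+\beta$.

It remains to show that each $\Phi_i$ tends to zero with $\eta$, uniformly over
all networks with $\N\le N$. Give the ports of $I$ independent times, uniform
in $[0,1]$, and let $D_t$ be the set of ports with time at most $t$. Write
$\Phi_i(t)$ and $\N(t)$ for the values in $S^{D_t}$.

\emph{Step 1. The loss controls $\Phi_1(t)$.} Close the ports in the order of
their times. By \eqref{loss}, the Cauchy--Schwarz inequality and $\E\N(t)\le N$,
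\begin{equation}\label{step1}
\eta\ge\int_0^1\E\sum_{k\in I\setminus D_t}\frac{w_k(t)^2}{T_k(t)}\,dt
\ge\frac1N\int_0^1\bigl(\E\Phi_1(t)\bigr)^2dt .
\end{equation}

\emph{Step 2. Stability.} We claim that, with an absolute constant $c$,
\begin{equation}\label{stable}
\E\Phi_i(t)\ge\Phi_i-c\sqrt t\,\N,\qquad i=1,2 .
\end{equation}
Fix $k\in I$ and condition on $k\notin D:=D_t$. Let $\hat S$ be $S^D$, extended
by zero. For a fixed vector $v$,
\[
(\hat S-S)v=(S^D-S_{RR})v_R-(Sv_R)_D-Sv_D .
\]
Each port lies in $D$ with probability at most $t$. So
Lemma~\ref{several}(i) gives
\[
\E\|(\hat S-S)v\|^2\le ct\|v\|^2,\qquad \E\|(\hat S-S)\delta_k\|^2\le2tT_k .
\]
Next, $W\delta_k=Sv$ for $v=(f_k-F)\overline{S\delta_k}$, and $\|v\|^2\le T_k$.
The same formula holds with $\hat S$ for the new matrix $\hat W$. It follows
that $\E\|(\hat W-W)\delta_k\|^2\le ctT_k$. The $k$-th terms of $\Phi_1$ and
$\Phi_2$ are sums of products of entries of the vectors $(S_{yk})_{y\ne k}$ and
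$W\delta_k$, both of norm at most $\sqrt{T_k}$. By the Cauchy--Schwarz
inequality they change by at most $c\sqrt t\,T_k$ in $L^1$. The event $k\in D$
costs a further $tT_k$. This proves \eqref{stable}.

\emph{Step 3. Conditioning on a resonance.} For $j\in I$ with $T_j>0$, let
$\E^*_j$ denote the average over $z_j$ for which $\zeta$ in \eqref{gamma} is
uniform. This law has density $h_j/T_j$, where
\[
h_j(z_j):=\frac{T_j^2}{|1-S_{jj}z_j|^2}\le4 .
\]
Let $\Phi_i^j$ be the value of $\Phi_i$ after closing $j$ alone, and put
$\Phi_i^*:=\sum_jT_j\E_j^*\Phi^j_i$. We claim that
\begin{equation}\label{tilt}
\Phi_i^*\le C_N\Bigl(\sqrt t+t^{-1}\sqrt{\E\Phi_i(t)}\Bigr),\qquad i=1,2,
\end{equation}
where $C_N$ depends only on $N$.

Put $h:=\sum_{j\in D_t}h_j(z_j)$. Given $j\in D_t$ and $z_j$, apply
\eqref{stable} to the network with $j$ closed, whose total coupling is at most
$N+4$. This gives
\[
\E[h\,\Phi_i(t)]\ge t\,\Phi_i^*-ct^{3/2}N(N+4).
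\]
On the other hand $\Phi_i(t)\le\N(t)$, so
\[
\bigl(\E[h\,\Phi_i(t)]\bigr)^2\le\E\Phi_i(t)\;\|h\|_{L^4}^2\,\|\N(t)\|_{L^2}.
\]
The variable $h$ is a sum of independent variables with values in $[0,4]$ and
total mean at most $N$. So its $L^4$-norm is bounded in terms of $N$. The last
factor is bounded by Lemma~\ref{several}(ii). This proves \eqref{tilt}.

\emph{Step 4. Lower bounds for $\Phi_i^*$.} By \eqref{gamma} and \eqref{Wnew},
closing $j$ makes $W'_{yk}$ a linear combination of $1$, $\zeta$ and
$\bar\zeta$. The coefficient of $\bar\zeta$ is
\[
T_j^{-1}\widetilde W_{yj}\overline{S_{kj}},\qquad
\widetilde W_{yj}:=W_{yj}+\overline{S_{jj}}\,\frac{w_j}{T_j}\,S_{yj}.
\]
Taking $y=k$ gives
$T_j\E_j^*|W'_{kk}|\ge|S_{kj}W_{kj}|-|w_j|K_{kj}/T_j$. Therefore
\begin{equation}\label{low1}
\Phi_1^*\ge\Phi_2-\Phi_1 .
\end{equation}
For $y\ne k$ we use Jensen's formula. It shows that $\exp\E^*_j\log|W'_{yk}|$
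is at least the modulus of the coefficient of $\bar\zeta$. The entry $S'_{yk}$
has the form $p_0+p_1\zeta$, and this expression equals $S_{yk}$ at
$\zeta=-\overline{S_{jj}}$. Hence
\[
\exp\E^*_j\log|S'_{yk}|=\max(|p_0|,|p_1|)\ge|S_{yk}|/2 .
\]
By the inequality of arithmetic and geometric means,
$2T_j\E^*_j|S'_{yk}W'_{yk}|\ge|S_{yk}S_{kj}\widetilde W_{yj}|$. Moreover
$\sum_{k,y}|S_{yk}S_{kj}S_{yj}|\le\sqrt N\,T_j$ by the Cauchy--Schwarz
inequality. Summation gives
\begin{equation}\label{low2}
2\Phi_2^*\ge\Phi_3-\sqrt N\,\Phi_1 .
\end{equation}

\emph{Step 5. Conclusion.} Given $t_0\in\,]0,\frac12]$, \eqref{step1} provides
$t\in[t_0,2t_0]$ with $\E\Phi_1(t)\le(N\eta/t_0)^{1/2}$. Use this $t$ in
\eqref{stable}, \eqref{tilt} and \eqref{low1}. Let $\eta\to0$ and then
$t_0\to0$. We find $\Phi_1+\Phi_2\le\omega(N,\eta)$, where
$\omega(N,\eta)\to0$ as $\eta\to0$ for every $N$.

Now fix $t$ and apply this bound to the random network $S^{D_t}$. The loss of
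$I\setminus D_t$ in that network has expectation at most $\eta$. For any $N'$
we obtain
\[
\E\Phi_2(t)\le\omega(N',\sqrt\eta)+N'\sqrt\eta+\E\N(t)^2/N' .
\]
By Lemma~\ref{several}(ii), the right side tends to zero, uniformly, as
$\eta\to0$ and then $N'\to\infty$. Finally \eqref{tilt} and \eqref{low2}, with
$\eta\to0$ and then $t\to0$, show that $\Phi_3\to0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{network}]
We choose, in this order, a large integer $\lambda$, a large $A$, a small
$\varepsilon_1$, a small $\eta$, a large integer $i_0$, and a small
$\varsigma$. Put $L_i:=8\lambda^i$ and $M:=2L_{i_0}$. The letter $c$ denotes
absolute constants. The symbol $o(1)$ denotes errors that tend to zero with
$\varsigma$ when the other parameters are fixed, uniformly in the network. We
call an entry \emph{negligible} if (b) bounds it. All errors caused by
negligible entries below are $o(1)$, because there are at most $n$ ports and
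all distances between them are at most $n$.

\emph{Step 1. The closing schedule.} The half-open squares of the grid
$L_i\Z^2$ that lie in $\Box_{3M}\setminus\Box_{2M}$ are said to have
\emph{level} $i$. For such a square $Q$, the \emph{depth} of $x\in Q$ is its
distance from $\partial Q$, and $Q^\circ$ is the set of points of depth at
least $4$. In \emph{stage} $i=1,\dots,i_0$ we treat the squares of level $i$
one after another, and close all ports in $Q^\circ$. We write $e^0$ for initial
values and $e^i$ for values at the end of stage $i$.

Up to the end of stage $i$, all closed ports have distance at least $4$ from
the grid lines of level $i$. Hypothesis (b) therefore has these consequences
for a square $Q$ of level $i$.
\begin{itemize}[itemsep=0pt,topsep=3pt]
\item If $x\in Q^\circ$, then $S_{xy}$ is negligible unless $y\in Q$ has depth
greater than $2$.
\item If $x\notin Q$, then $S_{xy}$ is negligible for all $y\in Q$ of depth at
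least $2$.
\item If $x\in Q$, then $S_{xy}$ is negligible unless $y$ is within distance
$2$ of $Q$.
\end{itemize}
Let $U$ be a union of squares of level $i$. By the first item and
\eqref{weight} with $\psi=1_U$, the quantity $e(U)$ is a supermartingale, up to
a total error $o(1)$, until the end of stage $i$. This remains true during
stage $i+1$ until a square that meets $U$ is treated. For $U=C$, the negative
term in \eqref{weight} shows that the total expected loss in all stages is at
most $e^0(C)+o(1)$. By (a), $e^0(C)\le cgM^2$.

\emph{Step 2. Second moments.} Let $Q$ have level $i$, and put $L:=L_i$. Choose
$c$-Lipschitz data that vanish outside $3Q$ and equal $x$ minus the centre of
$Q$ on $2Q$. Their initial energy is at most $c\,e^0(3Q)$, and their range has
diameter at most $cL$. By the third item, $e^i(Q)$ is at most twice their
energy after stage $i$, plus $o(1)$. So \eqref{L2} gives
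$\|e^i(Q)\|_{L^2}\le c(e^0(3Q)+L^2)+o(1)$. With (a) and the Cauchy--Schwarz
inequality, summation over the squares of level $i$ gives
\begin{equation}\label{UI}
\sum_Q\E\,e^i(Q)^2\le cg^2L^2M^2+o(1).
\end{equation}

\emph{Step 3. One square.} Let $Q$ have level $i\ge1$, and put $L:=L_i$ and
$L':=L_{i-1}$. When $Q$ is treated, we first run the procedure of
Lemma~\ref{ordered} on the ports in $Q^\circ$ with $s:=L'/\lambda$. Let $\tau$
be the time at which it stops. Afterwards we close the set $I$ of ports still
open in $Q^\circ$. Put $J:=Q\setminus Q^\circ$.

Let $Q^\partial$ be the union of the squares of level $i-1$ in $Q$ that touch
$\partial Q$. Let $\psi:=(1-\text{depth}/L')_+$ on $Q$, and $\psi:=0$
elsewhere. Then $\frac121_J\le\psi\le1_{Q^\partial}$, and $\psi$ is
$1/L'$-Lipschitz on $Q$. Closing a port $j\in Q^\circ$ therefore raises $B_\psi$
on average by at most $3T_j\theta_j^3/L'$, apart from negligible entries. Now
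\eqref{moments} and Step 1 give
\begin{equation}\label{wall}
\E\,e_\tau(J)\le2e^0(Q^\partial)+18\,e^0(Q)/\lambda+o(1).
\end{equation}

Let $\LL_Q$ be the loss of $I$ at time $\tau$, and consider the event
\[
\mathcal G_Q:=\{e_\tau(Q)\le AL^2,\ \LL_Q\le\eta L^2\}.
\]
All ports of $I$ have $\theta_k>s=L/\lambda^2$. So on $\mathcal G_Q$ their
total coupling is at most $N:=A\lambda^4$. Choose $\eta$ so that
Lemma~\ref{core} holds with this $N$, with $\varepsilon_1$, and with loss at
most $3\eta$.

Let $f$ be one coordinate of the nearest-point projection onto $\overline Q$,
rescaled to take values in $[0,1]$. For ports in $Q^\circ$, the difference
between this projection and the identity is seen only through negligible
entries. By \eqref{loss}, the loss of $I$ for $f$ is at most $2\eta+o(1)$ on
$\mathcal G_Q$, so Lemma~\ref{core} applies.

We use $\sum_{x\in I}e_x(f)=\sum_{x\in I}\sum_y|W_{xy}|^2$. The terms with
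$y\in I$ contribute at most $\varepsilon_1+\sum_{y\in J}e_y(f)+o(1)$, by
\eqref{coreeq}. Those with $y\in J$ contribute at most $\sum_{y\in J}e_y(f)$,
since $W$ is self-adjoint. Those with $y\notin Q$ contribute $o(1)$. Indeed, by
the first two items of Step 1, every product in
$W_{xy}=\sum_k(f_x-f_k)S_{xk}\overline{S_{yk}}$ then has a negligible factor.
Adding the two coordinates and restoring the scale, we obtain
\begin{equation}\label{cell}
e_\tau(Q)\le2\varepsilon_1L^2+3e_\tau(J)+o(1)\qquad\text{on }\mathcal G_Q .
\end{equation}

\emph{Step 4. Choice of the stage.} By Step 1, there is a stage $i\le i_0$ with
$\sum_Q\E\LL_Q\le cgM^2/i_0+o(1)$. For this stage, Markov's inequality gives
\[
\sum_Q\PP(\mathcal G_Q^c)\le\frac{cgM^2}{L^2}
\Bigl(\frac1A+\frac1{\eta i_0}\Bigr)+o(1).
\]
By (a) and the Cauchy--Schwarz inequality,
$\sum_Qe^0(Q^\partial)\le cgM^2\lambda^{-1/2}$. We estimate $\E e^i(Q)$ on
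$\mathcal G_Q$ by the supermartingale property, \eqref{cell} and \eqref{wall}.
On the complement we use the Cauchy--Schwarz inequality and \eqref{UI}. The
result is
\[
M^{-2}\,\E e^i(C)\le c\Bigl[\varepsilon_1+g\lambda^{-1/2}
+g^{3/2}\Bigl(\frac1A+\frac1{\eta i_0}\Bigr)^{1/2}\Bigr]+o(1).
\]
With the parameters chosen in the stated order, this is at most
$\varepsilon/2$.

Finally let $\chi$ be a $1/M$-Lipschitz function that equals $0$ on $\Box_{2M}$
and $1$ outside $\Box_{3M}$. After stage $i$, the entries between these two
sets are negligible, by (b) for $\Gamma=\partial\Box_{2M+2}$. So the energy of
$\chi$ has expectation at most $M^{-2}\E e^i(C)+o(1)\le\varepsilon$. Closing
the rest of $C$ does not increase this expectation. Once $C$ is closed, the
energy of $\chi$ is the sum in \eqref{smallcond}.
\end{proof}

\subsection{Decay of the Green function}

\begin{proof}[Proof of Proposition~\ref{poly}]
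We use coordinates in which $x=0$. The constants $C,\alpha$ may depend on $E$,
$p$ and $\varrho$, but not on $L$, $\Lambda$ or the parameters
$\varepsilon,g,M$ chosen below.

\emph{Step 1. The network.} Erase the marks of the blocks that contain $x$ and
$y$, and add $x$ and $y$ to $P$. Define
\begin{equation}\label{Sdef}
S:=1+2i\bigl[(H^0-E-i1_P)^{-1}\bigr]_{PP}.
\end{equation}
This matrix is symmetric, and it is unitary by the resolvent identity. The
rank-one perturbation formula shows that replacing $-i$ by the number $\sigma$
of \eqref{sigma} at a port amounts to closing that port with the phase $z$ of
\eqref{sigma}. All inverses involved exist almost surely: a null vector would
vanish at the open ports, and would then extend to a null vector of
$H_\Lambda-E$. By Lemma~\ref{phases}, given the background, the phases are
independent and uniform. The ports $x$ and $y$ are never closed. Let
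$S^{\mathrm{fin}}$ be the network obtained by closing all other ports, and let
$G_2$ be the $2\times2$ submatrix of $(H_\Lambda-E)^{-1}$ at $x,y$. Then
\begin{equation}\label{fin}
S^{\mathrm{fin}}_{xy}=\frac{2i\,G_\Lambda(x,y;E)}{\det(1-iG_2)}.
\end{equation}

\emph{Step 2. Decay across open ports.} Fix $r,\kappa$ from Lemma~\ref{screen},
for a small absolute failure probability. Call a cell \emph{$m$-regular} if
every self-avoiding nearest-neighbour path of $m$ cells starting from it
contains at least $m/2$ good cells. Goodness has a finite range of dependence.
So counting paths shows that a cell fails to be $m$-regular with probability at
most $e^{-m}$.

Close any set of ports, and let $k$ be an open port. Call a cell $Q$
\emph{active} if it is good and $5Q$ contains no closed port, does not contain
$k$, and avoids the blocks of $x$ and $y$. For a vertex $v$, let $\varphi(v)$
be the least number of active cells on a path of cells from $k$ to $v$. We
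claim that, for some $\alpha>0$,
\begin{equation}\label{agmon}
\sum_{v\text{ open}}e^{\alpha\varphi(v)}|S_{vk}|^2\le C .
\end{equation}
Let $u$ be the column at $k$ of the inverse in \eqref{Sdef}, with the closed
ports replaced as in Step 1. Then $|u(k)|\le1$ and $\varphi(k)=0$. Pair the
equation for $u$ with $e^{\alpha\varphi}u$ and take imaginary parts. This gives
\[
\sum_{v\text{ open}}e^{\alpha\varphi(v)}|u(v)|^2\le1+\sum_{|v-v'|=1}
\bigl|e^{\alpha\varphi(v)}-e^{\alpha\varphi(v')}\bigr|\,|u(v)|\,|u(v')| .
\]
The function $\varphi$ changes by at most one between adjacent cells, and only
if one of them is active. By \eqref{good}, for $\alpha\le1$ the last sum is at
most $c\alpha\kappa$ times the left side, with $c$ absolute. A small $\alpha$
proves \eqref{agmon}.

\emph{Step 3. Good annuli.} Let $\varepsilon>0$. We choose $g$ below, take $M$
and $\varsigma$ from Proposition~\ref{network}, and then let $L$ be large. Put
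$R_j:=10^j\sqrt L$, and let $j_1$ be the largest $j$ with $R_j\le L/2$. Then
$j_1\ge\frac13\log_{10}L$. For $0\le j<j_1$ put
\[
\ell:=2R_j/M,\qquad m_0:=\lfloor\ell/(10r)\rfloor,\qquad
\RR_j:=\Box_{8R_j}\setminus\Box_{2R_j}.
\]
For a cell $Q$, let $Y_Q$ be one plus the sum of all $m\le m_0$ for which $Q$
is not $m$-regular. Then $\E Y_Q^2\le C$.

Suppose that all cells meeting $\overline{\RR_j}$ are $m_0$-regular. Close the
ports in $\Box_{R_j}\setminus\{x\}$ with arbitrary phases. We check the
hypotheses of Proposition~\ref{network} for the resulting network, with $\ell$
as the unit of length and $n=CL^2$.

For (b), any path of cells that crosses $\Gamma$ and ends at distance at least
$\ell$ from it contains, if it is self-avoiding, at least $m_0/2$ active cells
within distance $\ell/2$ of $\Gamma$. By \eqref{agmon}, the entries in question
are at most $Ce^{-\alpha m_0/4}\le e^{-L^{1/3}}$. So (b) holds for large $L$.

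For (a), let $k\in\RR_j$ lie in an $m$-regular cell $Q$, where $m\le m_0$. Then
$\varphi(v)\ge m/2-25$ whenever $|v-k|_\infty\ge rm$. By \eqref{agmon}, the sum
of $K_{kv}$ over these $v$ is at most $Ce^{-\alpha m/2}$. Summing over $m$ gives
$\sum_vK_{kv}|k-v|^2\le CY_Q$ in lattice units. By the Cauchy--Schwarz
inequality, (a) then holds provided that
\begin{equation}\label{Ycond}
C\ell^{-2}\sum_{Q\cap\RR_j\neq\emptyset}Y_Q^2\le g^2M^2 .
\end{equation}
The left side has expectation at most $CM^2$.

Let $\mathcal A_j$ be the event that \eqref{Ycond} holds and all cells meeting
$\overline{\RR_j}$ are $m_0$-regular. By Markov's inequality we can choose $g$,
depending on $\varepsilon$ but not on $M$, so that
$\PP(\mathcal A_j)\ge1-\varepsilon$ for large $L$. The event $\mathcal A_j$
depends only on the background in $\Box_{9R_j}\setminus\Box_{R_j}$. Hence these
events are independent.

\emph{Step 4. Iteration.} Let $t_j$ be the value of $T_x^{1/4}$ after the ports
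in $\Box_{R_j}\setminus\{x\}$ have been closed. Write $\E_j$ for the
expectation given the background and these phases. By Lemma~\ref{oneport}(i)
and Jensen's inequality, $T_x^{1/4}$ is a supermartingale under closing. In
particular $\E_jt_{j+1}\le t_j$.

Suppose that $\mathcal A_j$ occurs. Divide the open ports other than $x$ into
the set $B$ of those in $\Box_{4R_j}$, the set $D$ of those in
$\Box_{6R_j}\setminus\Box_{4R_j}$, and the remaining set $O$. First close $D$.
Proposition~\ref{network} gives $\E_j\|S^D_{OB}\|_{\HS}^2\le\varepsilon$.
Hypothesis (b) for $\Gamma=\partial\Box_{2R_j}$ shows that $\|S_{Dx}\|$ and
$\|S^D_{Ox}\|$ are at most $CLe^{-L^{1/3}}$. By Lemma~\ref{several}(i),
\[
\|S^D_{Bx}\|\le t_j^2+\xi,\qquad \E_j\xi^2\le\|S_{Dx}\|^2 .
\]
Next close $B$. The coupling of $x$ is then $\|S^{D\cup B}_{Ox}\|^2$, and
Lemma~\ref{several}(iii) bounds the mean of its fourth root. Closing the
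remaining ports in $\Box_{R_{j+1}}\setminus\{x\}$ does not increase this mean.
We obtain
\[
\E_jt_{j+1}\le c_0\varepsilon^{1/4}t_j+e^{-L^{1/4}}\qquad\text{on }\mathcal A_j .
\]

Choose $\varepsilon$ with $c_0\varepsilon^{1/4}+\varepsilon\le10^{-48}$. Iterate
for a fixed background, starting from $t_0\le1$, and then average over the
background. By the independence of the $\mathcal A_j$,
\[
\E|S^{\mathrm{fin}}_{xy}|^{1/2}\le\E t_{j_1}
\le(c_0\varepsilon^{1/4}+\varepsilon)^{j_1}+j_1e^{-L^{1/4}}\le2L^{-16}.
\]
By \eqref{fin}, $|G_\Lambda(x,y;E)|\le|S^{\mathrm{fin}}_{xy}|(1+\|G_2\|)^2$. The
Cauchy--Schwarz inequality and \eqref{apriori} with $s=1/2$ now give
$\E|G_\Lambda(x,y;E)|^{1/8}\le CL^{-4}$. This implies \eqref{polyeq} for large
$L$.
\end{proof}

\begin{thebibliography}{AbAn79}
\frenchspacing

\bibitem[AbAn79]{AbAn79} Abrahams, E., Anderson, P.\,W., Licciardello, D.\,C.,
Ramakrishnan, T.\,V.: Scaling theory of localization: absence of quantum
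diffusion in two dimensions. Phys. Rev. Lett. \textbf{42}, 673--676 (1979)

\bibitem[Aiz94]{Aiz94} Aizenman, M.: Localization at weak disorder: some
elementary bounds. Rev. Math. Phys. \textbf{6}, 1163--1182 (1994)

\bibitem[AiEl06]{AiEl06} Aizenman, M., Elgart, A., Naboko, S., Schenker,
J.\,H., Stolz, G.: Moment analysis for localization in random Schr\"odinger
operators. Invent. Math. \textbf{163}, 343--413 (2006)

\bibitem[AiMo93]{AiMo93} Aizenman, M., Molchanov, S.: Localization at large
disorder and at extreme energies: an elementary derivation. Commun. Math. Phys.
\textbf{157}, 245--278 (1993)

\bibitem[AiWa15]{AiWa15} Aizenman, M., Warzel, S.: Random operators: disorder
effects on quantum spectra and dynamics. American Mathematical Society,
Providence, RI, 2015

\bibitem[BeOl26]{BeOl26} Becker, S., Oltman, I.: Quantum percolation conjecture
on regular trees. Preprint arXiv:2609.38017 (2026)

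\bibitem[Bor15]{Bor15} Bordenave, C.: On quantum percolation in finite regular
graphs. Ann. Henri Poincar\'e \textbf{16}, 2465--2497 (2015)

\bibitem[DaCh00]{DaCh00} Daboul, D., Chang, I., Aharony, A.: Series expansion
study of quantum percolation on the square lattice. Eur. Phys. J. B
\textbf{16}, 303--316 (2000)

\bibitem[Gri99]{Gri99} Grimmett, G.: Percolation, 2nd ed. Springer, Berlin,
1999

\bibitem[KiEg72]{KiEg72} Kirkpatrick, S., Eggarter, T.\,P.: Localized states of
a binary alloy. Phys. Rev. B \textbf{6}, 3598--3609 (1972)

\bibitem[KiMu06]{KiMu06} Kirsch, W., M\"uller, P.: Spectral properties of the
Laplacian on bond-percolation graphs. Math. Z. \textbf{252}, 899--916 (2006)

\bibitem[MuSt07]{MuSt07} M\"uller, P., Stollmann, P.: Spectral asymptotics of
the Laplacian on supercritical bond-percolation graphs. J. Funct. Anal.
\textbf{252}, 233--246 (2007)

\bibitem[Ope26]{Ope26} OpenAI: Pure-point spectrum for the two-dimensional
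Anderson model at every positive disorder. Preprint,
\texttt{github.com/openai/math} (2026)

\bibitem[ShAh82]{ShAh82} Shapir, Y., Aharony, A., Harris, A.\,B.: Localization
and quantum percolation. Phys. Rev. Lett. \textbf{49}, 486--489 (1982)

\bibitem[SoGr91]{SoGr91} Soukoulis, C.\,M., Grest, G.\,S.: Localization in
two-dimensional quantum percolation. Phys. Rev. B \textbf{44}, 4685--4688
(1991)

\bibitem[Sto11]{Sto11} Stolz, G.: An introduction to the mathematics of
Anderson localization. Contemp. Math. \textbf{552}, 71--108 (2011)

\bibitem[Ves05]{Ves05} Veseli\'c, I.: Spectral analysis of percolation
Hamiltonians. Math. Ann. \textbf{331}, 841--865 (2005)

\end{thebibliography}
\end{document}
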